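\documentclass[11pt]{amsart}
\usepackage{fullpage,hyperref}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb CP}
\newcommand{\RP}{\mathbb RP}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pone}{\mathcal P^1}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}
\title{Undecidability of the existence problem for foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of deciding whether a closed smooth $n$-manifold carries a smooth foliation of codimension $q$. For every $q\geq2$ and suitable $n$, we reduce Hilbert's tenth problem over $\Q$ to this problem. By the recent negative solution of the former, the latter is undecidable. For even $q\neq4,6$ this happens already when $n=2q+4$, the first dimension in which Bott's obstruction can be nonzero. For manifolds with boundary, we deduce undecidability from Matiyasevich's theorem alone.
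\end{abstract}
\maketitle

\section{Introduction}

Which closed manifolds admit a foliation of a given codimension? This is one of the oldest questions of foliation theory; its early history is told in \cite{Lawson}. Thurston answered it in codimension one: a closed connected manifold has such a foliation exactly when its Euler characteristic is zero \cite{Th1}. In codimension $q\geq2$ he proved an $h$-principle \cite{ThQ}, which converts the question into a lifting problem involving Haefliger's classifying space $B\Gamma_q$ \cite{Hae}.

No criterion comparable to the one in codimension one has come out of this conversion. An evident reason is that the homotopy type of $B\Gamma_q$ is poorly understood. We show that there is a further reason, which no information about $B\Gamma_q$ can remove. Our main result, Theorem \ref{main}, constructs from any polynomial with integer coefficients a closed manifold which has a foliation of codimension $q$ if and only if the polynomial has a rational zero.

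Deciding whether a polynomial has a rational zero is Hilbert's tenth problem over $\Q$. Its negative solution appeared in 2026 in a preprint of OpenAI \cite{OAI}; it also follows from the theorem of Bhargava and Burungale that $\Z$ is Diophantine in $\Q$ (see \cite[Theorem A]{BB}). Our two theorems do not depend on these preprints, but the following two corollaries do.

\begin{cor}\label{dichotomy}
Fix $q\geq1$. There is an algorithm which decides whether a closed smooth manifold has a smooth foliation of codimension $q$ if and only if $q=1$.
\end{cor}

As in the work of Nabutovsky \cite{Nab}, undecidability forces geometric complexity.

\begin{cor}\label{lipschitz}
No algorithm assigns to each closed $8$-manifold $M\subset\R^m$ a number $L$ such that, if $M$ has a foliation of codimension two, then it has one whose field of normal planes $M\to\Gr_2(\R^m)$ is $L$-Lipschitz.
\end{cor}

\subsection{Plane fields vs.~foliations}

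A foliation splits the tangent bundle as $F\oplus N$, with $F$ tangent to the leaves. Bott \cite{Bott} found that not every splitting arises in this way, even up to homotopy: the rational Pontryagin ring of $N$ must vanish above degree $2q$. In the opposite direction, every plane field of codimension $q\geq 2$ on a manifold of dimension $n\leq q+2$ is homotopic to a foliation \cite{ThQ,ThDiff}. The Haefliger--Thurston conjecture predicts the same for $n\leq2q+1$; see \cite{Nar}.

These results concern a given plane field, and for a given plane field Bott's condition is easy to test. In the existence problem the plane field is not given. The characteristic classes of $N$ are then unknowns, and Bott's theorem is a system of polynomial equations for them. This is the source of undecidability. Indeed, in one of our families every manifold has a plane field of the required codimension (Remark \ref{planes}).

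\subsection{Old and new results}

The situation for closed manifolds of dimension $n$ is as follows. Here ``undecidable'' means that Theorem \ref{main} provides a reduction from Hilbert's tenth problem over $\Q$.
\begin{description}
\item[Codimension one] The problem is decidable, by Thurston's criterion.
\item[Codimension two] It is undecidable for all even $n\geq8$.
\item[Codimension three] It is undecidable for all $n\geq21$ with $n\equiv1\pmod4$.
\item[Codimension $q\geq4$] It is undecidable for all $n\geq5q+5$.
\item[Even codimension $q\geq8$] It is undecidable for all even $n\geq2q+4$.
\end{description}
Our examples are simply connected, except when $q=4$, where they have fundamental group $\Z/2$. So the result owes nothing to undecidability in group theory.

For even $q$, Bott's theorem says nothing below degree $2q+4$. Thus the bounds $n\geq8$ and $n\geq2q+4$ cannot be lowered without a new obstruction to integrability. For $q=2,3$, some congruence condition on $n$ is needed if the examples are to be orientable. A closed orientable manifold of dimension $3$ mod $4$ has three independent vector fields \cite{Dupont}, and hence has foliations of both these codimensions. We do not give a complete list of the undecidable pairs $(n,q)$.

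Finally, Theorem \ref{boundary} states that it is undecidable whether a compact $9$-manifold has a foliation of codimension two transverse to its boundary. This uses only Hilbert's tenth problem over $\Z$.

\subsection{Methods}

Diophantine equations were encoded in extension problems by \v Cadek, Kr\v c\'al, Matou\v sek, Vok\v r\'inek and Wagner \cite{CKMVW}. Manin and Weinberger \cite{MW} proved the undecidability of immersibility by making the unknown a characteristic class of a normal bundle, applying an $h$-principle, and locating a suitable manifold by exhaustive search. We use these techniques as well. Foliations present two further difficulties.

First, a solution of Bott's equations must be turned into a foliation in a range of dimensions where $B\Gamma_q$ is not understood. Products of codimension two examples are known to give nonzero powers of $p_1$ up to Bott's bound \cite[p.~397]{Lawson}. In \S\ref{S:realize} we symmetrize such products and apply a plus construction. This realizes a fixed multiple of any sufficiently nilpotent class of degree four.

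Second, Bott's equations are homogeneous, so zero is always a solution. We must build manifolds in which \emph{every} possible normal bundle has a nonzero rational characteristic class, without prescribing the size of that class. The three cases of Theorem \ref{main} do this using, respectively, the Euler characteristic, the Steenrod power $\Pone$ at the prime $3$, and Stiefel--Whitney classes.

\section{Building blocks}

We write $\eps^j$ for the trivial bundle of rank $j$, and $z[\alpha]$ for the value of a cohomology class $z$ on a homology or homotopy class $\alpha$. A map is \emph{$j$-connected} if it is bijective on $\pi_i$ for $i<j$ and surjective on $\pi_j$. Foliations are $C^\infty$ unless stated otherwise.

\subsection{Haefliger bundles}

Call a real vector bundle of rank $q$ \emph{Haefliger} if it is the normal bundle of a smooth Haefliger structure, that is, if its classifying map lifts to $B\Gamma_q$. Flat bundles and tangent bundles of manifolds are Haefliger, and the property is preserved by pullbacks and direct sums. We need three facts from foliation theory.

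\begin{prop}\label{known}
Let $q\geq2$.
\begin{enumerate}[(a)]
\item If $N$ is the normal bundle of a $C^2$ foliation of codimension $q$, then every product of rational Pontryagin classes of $N$ of degree greater than $2q$ is zero \cite{Bott}.
\item Let $W$ be a compact manifold and $N\subset TW$ a Haefliger subbundle of rank $q$ which lies in $T\partial W$ along $\partial W$. Then $W$ has a foliation of codimension $q$ transverse to $\partial W$ \cite{ThQ}.
\item The homotopy fiber of $B\Gamma_q\to BO_q$ is $(q+1)$-connected \cite{ThDiff}. Hence any extension of a Haefliger bundle of rank $q$ over cells of dimension at most $q+2$ is Haefliger.
\end{enumerate}
\end{prop}

In (b), one applies Thurston's theorem first to $\partial W$, and then to $W$ relative to a collar.

\subsection{Bundles and surgery}\label{S:surgery}

For $q\geq3$ we have $\pi_2(BSO_q)=\Z/2$ and $\pi_3(BSO_q)=0$. If also $q\neq4$, an element of $\pi_4(BSO_q)$ is determined by $p_1$, and every multiple of $4$ occurs. An element of $\pi_4(BSO_4)$ is determined by $p_1$ and the Euler class $e$, and every pair $(4s,4s)$ occurs.

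Let $\tau$ be an oriented stable bundle over a connected complex $B$ of finite type. A \emph{$(B,\tau)$-manifold} is a closed manifold with a map to $B$ and an identification of its stable tangent bundle with the pullback of $\tau$. By the Pontryagin--Thom construction and Serre's theorem, every class in $H_n(B;\Q)$ has a nonzero multiple represented by such a manifold. If $2j\leq n$, the map to $B$ can be made $j$-connected by a $(B,\tau)$-bordism whose handles have index at most $j$ \cite[Theorem 1.2]{Wall}.

\begin{lem}\label{euler}
Let $M$ be a closed connected oriented manifold of even dimension $n$. Two oriented bundles of rank $n$ over $M$ which are stably isomorphic and have the same Euler number are isomorphic.
\end{lem}
\begin{proof}
They are the orthogonal complements of two unit sections of one oriented bundle of rank $n+1$. The only obstruction to a homotopy between the sections lies in $H^n(M;\Z)=\Z$, and the Euler numbers differ by twice this obstruction, up to sign.
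\end{proof}

The next lemma moves foliations across cobordisms. It uses a vector field as in Reinhart \cite{Rei}.

\begin{lem}\label{transfer}
Let $W$ be a connected cobordism between closed $n$-manifolds $G$ and $M$, obtained from $G\times I$ by attaching handles of index at most $n-q$, with $\chi(W,G)=0$. Suppose $W$ carries a Haefliger bundle $N$ of rank $q\geq2$ whose restriction to $G$ embeds in $TG$. Then $W$ has a foliation of codimension $q$ transverse to its boundary. In particular, $M$ has a foliation of codimension $q$.
\end{lem}
\begin{proof}
Since $W$ is connected and $\chi(W,G)=0$, there is a nowhere zero vector field on $W$ pointing inward along $G$ and outward along $M$. Choose a complement $T\subset TW$ which agrees with $T\partial W$ along the boundary. The Stiefel manifold $V_q(\R^n)$ is $(n-q-1)$-connected, so the embedding $N|_G\to T|_G$ extends over the handles. Now apply Proposition \ref{known}(b).
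\end{proof}

\subsection{Finite descriptions}\label{S:search}

We present a compact manifold as a semialgebraic $C^3$ submanifold of a Euclidean space, defined over the real algebraic numbers. Every compact smooth manifold has such a presentation, which determines it up to diffeomorphism. Maps, homotopies, vector bundles, bundle isomorphisms and Morse functions can be presented semialgebraically in the same way \cite{BCR}.

Below we prove the existence of finite collections of such objects subject to conditions of three kinds.
\begin{itemize}
\item First-order conditions, such as being a submanifold, a homotopy, a bundle isomorphism, or a Morse function with given indices. These are decidable by the Tarski--Seidenberg theorem.
\item Conditions on homology, cup products and Steenrod operations, possibly in a double cover. These are decidable because semialgebraic sets can be triangulated effectively \cite{BPR}.
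\item Triviality of fundamental groups. When it holds, this has a finite certificate.
\end{itemize}
A map to an Eilenberg--MacLane space is recorded by cocycles, and the connectivity of a map is certified using the Hurewicz theorem. Therefore, as in \cite{MW}, we can \emph{find} a collection which is known to exist by enumerating all candidates together with all certificates. Constants and spaces which depend only on $n$ and $q$ are treated as part of the algorithm.

\subsection{Diophantine equations}

We put equations into three normal forms. Part (b) is a version of an observation of R.~M.~Robinson; see \cite{Smo}.

\begin{lem}\label{dioph}
For each of the following properties, there is an algorithm which, given $f\in\Z[x_1,\ldots,x_m]$, produces quadratic forms $Q_i\in\Z[z_0,\ldots,z_r]$ with that property.
\begin{enumerate}[(a)]
\item If $f$ has a rational zero, the $Q_i$ have a common integer zero with $z_0$ prime to $6$. Otherwise they have no common rational zero with $z_0\neq0$.
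\item The $Q_i$ have a nontrivial common rational zero if and only if $f$ has a rational zero.
\item (For a given integer $D\geq1$.) If $f$ has an integer zero, the $Q_i$ have a common integer zero with $z_0=1$. Otherwise they have no common integer zero with $z_0$ dividing $D$.
\end{enumerate}
\end{lem}
\begin{proof}
Any system of equations becomes a system of degree at most two after we add a variable for each monomial up to its degree. We then homogenize to degree two using $z_0$. It remains to choose the systems.

For (a), let $f^h(y_0,\ldots,y_m)$ be the homogenization of $f$, and take
\[f^h(y_0,\ldots,y_m)=0,\qquad y_0w=s^2-73.\]
A rational solution has $y_0\neq0$ and so gives a zero of $f$. Conversely, given a rational zero of $f$, take the $y_i$ to be integers with $y_0\neq0$. Since $73$ is a square in $\Z_2$ and in $\Z_3$, we can choose an integer $s$ for which the denominator of $w$ is prime to $6$. Then all monomials have denominators prime to $6$.

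For (b), start with the same system. If it is solvable, we can rescale so that all $|y_i|\leq1$, and choose a rational $s\in[8,9]$ so close to $\sqrt{73}$ that $|w|\leq1$. The sum of the squares of all the variables, including the monomials, is then at most a computable integer $R$. Add four more variables and the equation $\sum_{i\geq1}z_i^2=Rz_0^2$. Solvability is preserved by the four squares theorem, and now $z_0=0$ implies $z=0$.

For (c), take the equation $f=0$ and include each $x_i^D$ among the monomials. If $x\in\Q$ and $Dx^D\in\Z$, then $x\in\Z$, since $2^D>D$.
\end{proof}

\section{Realizing characteristic classes}\label{S:realize}

\subsection{Removing finite obstructions}

Let $P$ be one of the following spaces:
\begin{itemize}
\item $K(\Z,4)$, with fundamental class $\iota$;
\item the homotopy fiber $P_{d,j}$ of $\iota^j:K(\Z,d)\to K(\Z,dj)$, where $d\in\{2,4\}$ and $j\geq2$;
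\item the space $P_{\mathrm{tw}}$ which classifies a class $w\in H^1(-;\Z/2)$, classes $\iota\in H^4(-;\Z)$ and $\iota'\in H^4(-;\Z^w)$, and trivializations of $\iota\iota'$ and $\iota^2-2\iota'^2$.
\end{itemize}
Here $\Z^w$ denotes the integers twisted by $w$. Concretely, a simplex of $P_{d,j}$ is a pair $(\iota,c)$ of cochains on a standard simplex with $\delta\iota=0$ and $\delta c=\iota^j$, and $P_{\mathrm{tw}}$ is defined similarly. Since the relations form regular sequences,
\begin{equation}\label{rings}
H^*(P_{d,j};\Q)=\Q[\iota]/(\iota^j),\qquad
H^*(\widetilde P_{\mathrm{tw}};\Q)=\Q[\iota,\iota']/(\iota\iota',\,\iota^2-2\iota'^2),
\end{equation}
where the tilde denotes the universal cover. Let $P_0\subset P$ be the subspace where all the integral cochains vanish. It is a point in the first two cases and $B\Z/2$ in the third.

Multiplying $\iota$ and $\iota'$ by $m$, and the trivializing cochains by the appropriate power of $m$, defines a self-map $\psi_m$ of $P$ fixing $P_0$. These maps satisfy $\psi_m\psi_{m'}=\psi_{mm'}$. Using such maps to kill torsion is a standard device in rational homotopy theory; compare \cite[\S12]{Sul}.

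\begin{lem}\label{lift}
\begin{enumerate}[(a)]
\item For every $i$ and every finite local coefficient system $A$, some $\psi_m$ acts as zero on $H^i(P,P_0;A)$.
\item Let $h:(Z,Z_0)\to(P,P_0)$ be a map from a connected complex of finite type which restricts to a homotopy equivalence $Z_0\to P_0$. Suppose that $h$ is bijective on $\pi_1$, surjective on $\pi_2$, and a rational equivalence on universal covers. Then over any given skeleton of $P$, some $\psi_m$ lifts through $h$ up to homotopy.
\end{enumerate}
\end{lem}
\begin{proof}
The telescope of $\psi_2,\psi_3,\psi_4,\ldots$ has a universal cover whose homotopy groups are rational vector spaces. Hence its homology relative to $P_0$ with finite coefficients vanishes. This homology is a direct limit of copies of the finite group $H_i(P,P_0;A)$, so some $\psi_m$ acts as zero on that group. Applying this to the Pontryagin dual of $A$ gives (a).

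In (b), the homotopy fiber of $h$ is simply connected and has finite homotopy groups. We lift through the Moore--Postnikov tower of $h$ relative to $P_0$. At each stage the obstruction lies in a group as in (a), so it vanishes after we precompose with a further $\psi_m$. Only finitely many stages are needed.
\end{proof}

\subsection{Haefliger bundles with prescribed classes}

\begin{prop}\label{realize}
For each $q\geq2$ there is an even integer $\lambda>0$ such that the following hold for every complex $X$ of dimension at most $2q+6$. The hypotheses are in integral cohomology and the conclusions are in rational cohomology.
\begin{enumerate}[(a)]
\item For every $z\in H^4(X)$ there is an oriented bundle of rank $3$ with $p_1=\lambda z$.
\item If $y\in H^2(X)$ and $y^3=0$, some map $X\to\CP^2$ pulls the generator back to $\lambda y$.
\item Let $q=3$ or $q\geq5$. If $z\in H^4(X)$ and $z^{\lceil q/2\rceil}=0$, there is an oriented Haefliger bundle of rank $q$ with $p_1=\lambda z$. If $q$ is even, it can be chosen to embed in $\eps^{2q+1}$.
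\item Let $q=4$. If $z\in H^4(X;\Z)$ and $z'\in H^4(X;\Z^w)$ satisfy $zz'=0$ and $z^2=2z'^2$, there is a Haefliger bundle of rank $4$ with $w_1=w$, $p_1=\lambda z$ and twisted Euler class $\lambda z'$.
\end{enumerate}
\end{prop}
\begin{proof}
Each part remains true when $\lambda$ is replaced by a multiple, so we may treat them separately. In each part the data are pulled back from a skeleton of one of the spaces $P$. Parts (a) and (b) follow by applying Lemma \ref{lift} to $p_1:BSO_3\to K(\Z,4)$ and to $\CP^2\to P_{2,3}$.

For (c) and (d), let $K$ be the space of unoriented $2$-planes in $\R^\infty$ which either lie in $\R^4$ or contain the first basis vector. Thus
\[K=\Gr_2(\R^4)\cup_{\RP^2}\RP^\infty.\]
The tautological bundle $\gamma$ is flat over $\RP^\infty$, and the remaining cells have dimension at most $4$. So $\gamma$ is Haefliger by Proposition \ref{known}(c). The orientation cover of $\Gr_2(\R^4)$ is $S^2\times S^2$, where the Euler class $x$ of $\gamma$ has nonzero square. Up to homotopy, the orientation cover of $K$ is obtained from it by coning off a homologically essential $2$-sphere on which $x$ vanishes. Its rational cohomology is therefore $\Q[x]/(x^3)$, and the deck transformation negates $x$.

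Form the homotopy orbit space $Z_a=(K^a\times E\Sigma_a)/\Sigma_a$ of the symmetric group, with the bundle $\zeta$ of rank $2a$ induced by $\gamma\times\cdots\times\gamma$. Products of local diffeomorphisms of $\R^2$, composed with permutations of the factors, are local diffeomorphisms of $\R^{2a}$. This gives a homomorphism of groupoids $\Gamma_2^a\rtimes\Sigma_a\to\Gamma_{2a}$, and the composite
\[Z_a\to(B\Gamma_2^a\times E\Sigma_a)/\Sigma_a\simeq B(\Gamma_2^a\rtimes\Sigma_a)\to B\Gamma_{2a}\]
shows that $\zeta$ is Haefliger. Taking invariants in $\Q[x_1,\ldots,x_a]/(x_i^3)$, we find
\[H^*(Z_a;\Q)=\Q[u]/(u^{a+1}),\qquad u=p_1(\zeta)=x_1^2+\cdots+x_a^2.\]
For $a=2$, the rational cohomology of the double cover which orients $\zeta$ has the basis $1$, $u$, $e=x_1x_2$, $e^2$. Here $e$ is the Euler class, and $ue=0$, $u^2=2e^2$. These are the rings \eqref{rings}.

For (c), let $a=\lceil q/2\rceil-1$ and $\nu=\zeta\oplus\det\zeta\oplus\eps^{q-2a-1}$. For (d), let $a=2$ and $\nu=\zeta$. In both cases $\nu$ is a Haefliger bundle of rank $q$. Let $\pi$ be the image of $w_1(\nu):\pi_1(Z_a)\to\Z/2$, which is trivial in (c) and $\Z/2$ in (d).

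We now perform a rational version of Quillen's plus construction. Attach finitely many $2$-cells, say $s$ of them, to kill the kernel of $w_1(\nu)$. The $\pi$-cover of $Z_a$ has no rational homology in degrees $1$ and $2$, so the new space has $\pi_2\otimes\Q\cong\Q[\pi]^s$. Choose a basis of this module lying in $\pi_2$, and attach $3$-cells along twice its elements. The result $Z$ has fundamental group $\pi$, and $H_*(Z,Z_a;\Q[\pi])=0$. The bundle $\nu$ extends over $Z$ because $\pi_2(BO_q)=\Z/2$, and the extension is Haefliger.

Let $Z_0$ be a point in (c), and $\RP^\infty$ in the first factor of $K^2$ in (d). For a sufficiently divisible integer $c$, the class $cu$, respectively the pair $(cu,ce)$, lifts to integral cohomology relative to $Z_0$ and satisfies the defining relations of $P=P_{4,a+1}$, respectively $P=P_{\mathrm{tw}}$, there. This gives a map $h$ satisfying the hypotheses of Lemma \ref{lift}(b). Pulling $\nu$ back along a lift of $\psi_m$, with $c$ dividing $m$, gives the required bundle on the $(2q+8)$-skeleton of $P$, with $\lambda=m/c$.

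It remains to embed the bundle in $\eps^{2q+1}$ when $q\geq6$ is even. The obstructions lie in $H^{i+1}(P;\pi_i(V_q(\R^{2q+1})))$. The coefficients are finite for $i\leq2q+2$, and $P$ has no rational cohomology above degree $2q-4$. Thus each obstruction is a sum of a class with finite coefficients and Bocksteins of such classes. By Lemma \ref{lift}(a), those of degree at most $2q+6$ can be killed successively by further maps $\psi_m$.
\end{proof}

\subsection{A complex which encodes an equation}

Fix $q\geq3$ and put $k=\lfloor q/2\rfloor+1$, so that $p_1^k$ is the first power of $p_1$ to which Bott's theorem applies. Let $\Lambda$ be any positive multiple of $4\lambda$.

\begin{lem}\label{X}
Given an integer polynomial $f$, one can compute a connected finite complex $X$ of dimension $4k$ and a class $\alpha\in\pi_4(X)$, on which some integral cohomology class takes the value $1$, with the following properties.
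\begin{enumerate}[(a)]
\item If some $z\in H^4(X;\Q)$ has $z^k=0$ and $z[\alpha]\neq0$, then $f$ has a rational zero.
\item If $f$ has a rational zero, then every residue class mod $48$ contains an integer $t$ such that $X$ carries a Haefliger bundle $N$ of rank $q$ with $p_1(N)[\alpha]=\Lambda t$. If $q\neq4$, then $N$ is oriented. If $q=4$, then $\alpha^*N$, suitably oriented, has Euler number $\Lambda t$. If $q\geq6$ is even, then $N$ embeds in $\eps^{2q+1}$.
\item For every integer $t$, there is an oriented bundle of rank $3$ over $X$ with $p_1[\alpha]=\Lambda t$.
\end{enumerate}
The complex is simply connected unless $q=4$, when $\pi_1(X)=\Z/2$. For even $q\geq6$, it is a closed stably parallelizable manifold.
\end{lem}
\begin{proof}
Take the forms $Q_i$ on $V=\Z^{r+1}$ from Lemma \ref{dioph}(a).

Suppose first that $q\neq4$. Let $K_V=K(V^*,4)$, so that $H^4(K_V)=V$ and $H_{4k}(K_V;\Q)$ is the space of rational forms of degree $k$ on $V$. If $q$ is odd, consider the forms $\Phi=z_0^{k-2}Q_i$. If $q$ is even, consider the single form $\Phi=z_0^{k-4}\sum_iQ_i^2$. Represent a nonzero multiple of each $\Phi$ by a closed connected stably parallelizable manifold $X_\Phi\to K_V$. If $k\geq3$, make this map $5$-connected by surgery. Let $X$ be obtained from $\coprod X_\Phi$ by attaching cells of dimension at most $5$ to make the map to $K_V$ $5$-connected; for even $q$ no cells are needed. Then
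\[H^4(X)=V,\qquad \pi_4(X)=V^*,\qquad H^i(X)=\bigoplus_\Phi H^i(X_\Phi)\quad(i\geq6).\]
Let $\alpha$ be the functional $z_0$. Part (a) is immediate, and (c) follows from Proposition \ref{realize}(a).

If $f$ has a rational zero, the $Q_i$ have a common zero $z\in V$ with $z_0$ prime to $6$. By taking multiples we can put $t=z_0$ in any residue class mod $48$. For odd $q$ we have $z^k=0$, and $k=\lceil q/2\rceil$. For even $q$, all first derivatives of $\Phi$ vanish at $z$, so $z^{k-1}v=0$ for all $v\in V$. As $H^{4k-4}(X)\cong H_4(X)=V^*$ by Poincar\'e duality, we get $z^{k-1}=0$, and $k-1=\lceil q/2\rceil$. In both cases Proposition \ref{realize}(c), applied to $(\Lambda/\lambda)z$, gives (b).

Now let $q=4$, so $k=3$. Identify $V\oplus V$ with $\Z[\sqrt{-2}]^{r+1}$ by $s=z+\sqrt{-2}\,z'$. Let $K_V$ be the homotopy orbit space of $K((V\oplus V)^*,4)$ under complex conjugation. The first copy of $V$ gives classes in $H^4(K_V;\Z)$, and the second gives classes in $H^4(K_V;\Z^w)$. The cubic forms
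\[\Phi_i(s)=\operatorname{Re}\bigl(\bar s_0\,Q_i(s)\bigr)\]
are invariant under conjugation, so they define classes in $H_{12}(K_V;\Q)$. Construct $X$ from them as before, and let $\alpha$ be the functional $z_0+2z_0'$. Then $H^4(X;\Q)$ is the first copy of $V\otimes\Q$, on which $\Phi_i=z_0Q_i(z)$. Parts (a) and (c) follow.

For (b), take $z\in V$ as above, and write $Q_i(\cdot,\cdot)$ and $\Phi_i(\cdot,\cdot,\cdot)$ for the polarizations. Since $Q_i(z)=0$, for $\theta,\theta'\in\Z[\sqrt{-2}]$ and any $v$ we have
\[3\Phi_i(\theta z,\theta'z,v)=2\operatorname{Re}(\bar\theta\theta')\cdot z_0\operatorname{Re}Q_i(z,v).\]
By Poincar\'e duality, the classes $u=2z$ and $u'=\sqrt{-2}\,z$ therefore satisfy $uu'=0$ and $u^2=2u'^2$ on the double cover of each $X_{\Phi_i}$. By the transfer, $2u$ and $2u'$ satisfy these relations on $X$ itself. Both take the value $4z_0$ on $\alpha$. Now apply Proposition \ref{realize}(d) to their multiples by $\Lambda/4\lambda$.

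The conditions which define $X$ and $\alpha$ are of the kinds listed in \S\ref{S:search}, so they can be found by search.
\end{proof}

\section{Foliations of closed manifolds}

\begin{thm}\label{main}
Suppose that one of the following holds:
\begin{enumerate}[(i)]
\item $q=2$ and $n\geq8$ is even;
\item $q\geq8$ is even and $n\geq2q+4$ is even;
\item $q\geq3$ and $n\geq5q+5$, with $n\equiv1\pmod4$ if $q=3$.
\end{enumerate}
Then there is an algorithm which assigns to each integer polynomial $f$ a closed connected oriented smooth $n$-manifold $M$ with the following properties. If $f$ has a rational zero, then $M$ has a $C^\infty$ foliation of codimension $q$. Otherwise $M$ has no $C^2$ foliation of codimension $q$. The manifold $M$ is simply connected unless $q=4$, when $\pi_1(M)=\Z/2$.
\end{thm}

\begin{proof}
In each case we construct $M$ from $f$, without reference to any zero of $f$, by making choices subject to conditions of the kinds listed in \S\ref{S:search}. Thus $M$ can be computed, and our task is to prove the two implications. When a foliation of $M$ is given, we write $TM=F\oplus N$, where $N$ is the normal bundle.

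\subsubsection*{Codimension two}
Take the forms $Q_i$ from Lemma \ref{dioph}(b) and let $\Phi=\sum Q_i^2$. We first construct a closed simply connected stably parallelizable manifold $E$.

If $n\neq10$, let $E$ be an $8$-manifold with a $4$-connected map to $K(\Z^{r+1},2)$ representing a nonzero multiple of $\Phi$. If $n=10$, let $E$ be a $10$-manifold with a $5$-connected map to $K(\Z^{r+2},2)$ representing a nonzero multiple of $\Psi(z,t)=t\Phi(z)+t^5$. In either case:
\begin{enumerate}
\item if $0\neq y\in H^2(E;\Q)$ and $y^4=0$, then $f$ has a rational zero;
\item if $f$ has a rational zero, then some primitive $y\in H^2(E;\Z)$ has $y^3=0$.
\end{enumerate}
In dimension $8$, (1) is clear. In dimension $10$, $y^4=0$ implies $\partial_t\Psi=\Phi(z)+5t^4=0$ at $y=(z,t)$, so $t=0$ and $\Phi(z)=0$. For (2), let $z$ be a primitive common zero of the $Q_i$. The first derivatives of $\Phi$ vanish at $z$, and the second derivatives of $\Psi$ vanish at $(z,0)$. So the cube of the corresponding class $y$ pairs trivially with all products of classes of degree $2$. By the connectivity assumption, $H^6(E)\cong H_{\dim E-6}(E)$ is free and is detected by such products. Hence $y^3=0$.

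Let $M_0=E$ if $n\leq10$, and $M_0=E\times S^{n-8}$ otherwise. Since $M_0$ is stably parallelizable, $\chi(M_0)$ is even. Form $M$ by taking connected sums with copies of $S^3\times S^{n-3}$ or $S^4\times S^{n-4}$ until $\chi(M)=2\lambda$. The natural map $M\to E$ is bijective on $H^2$ and injective on rational cohomology.

If $M$ has a foliation of codimension two, then $e(N)e(F)=e(TM)\neq0$, so $e(N)\neq0$. By Bott's theorem, $e(N)^4=p_1(N)^2=0$ rationally. Thus $f$ has a rational zero by (1).

Conversely, let $y$ be as in (2). By Proposition \ref{realize}(b), the oriented plane bundle $N$ over $M$ with $e(N)=\lambda y$ is pulled back from $\CP^2$. It is therefore Haefliger, by Proposition \ref{known}(c), and has a complement $F_0$ in $\eps^n$. Since $y$ is primitive, there is an embedded $S^2\times D^{n-2}\subset M$ with $y[S^2]=1$. The bundle $F_0$ is trivial there because $\lambda$ is even. Cut $F_0$ along $S^2\times S^{n-3}$ and reglue by the clutching function of $TS^{n-2}$. The resulting bundle $F$ is stably isomorphic to $F_0$, and $e(F)-e(F_0)$ is Poincar\'e dual to $\pm2[S^2]$. Hence $N\oplus F$ is stably trivial and, suitably oriented, has Euler number $2\lambda$. By Lemma \ref{euler} it is isomorphic to $TM$, and Proposition \ref{known}(b) gives a foliation.

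\subsubsection*{Even codimension: the construction}
Assume (ii). Take $X$ and $\alpha$ from Lemma \ref{X}, with $\Lambda$ divisible by $3$. Here $X$ is a manifold of dimension $4k=2q+4$. Let $Z=X\times S^{n-4k}$, or $Z=X$ if $n=4k$. Let $\xi$ be an oriented bundle of rank $3$ over $Z$ with $p_1(\xi)[\alpha]=4\Lambda$. We first modify $Z$ at the prime $3$.

\begin{lem}\label{E}
There are a closed simply connected $n$-manifold $E$, a map $g:E\to Z$ of nonzero degree which is bijective on $H^4(-;\Q)$, and a lift $\alpha_E\in\pi_4(E)$ of $\alpha$, such that $TE\cong g^*\xi\oplus\eps^{n-3}$ and
\begin{itemize}
\item[$(*)$] every class in $H^q(E;\F_3)$ has the form $\Pone u$, where $u\in H^{q-4}(E;\F_3)$ has zero product with every integral class of degree $4$, and $u[\alpha_E]=0$ if $q=8$.
\end{itemize}
\end{lem}
\begin{proof}[Proof of the lemma]
For each $q$-cell $c$ of $Z$, take a Moore space $A_c=S^{q-4}\cup_3e^{q-3}$ and a map $a_c:S^{q-1}\to S^{q-4}\subset A_c$ detected by $\Pone$. Form $Z'$ from $Z^{(q-1)}\vee\bigvee_cA_c$ by attaching each $c$ along the sum of its original attaching map and $a_c$. Pinching the $q$-cells gives a map
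\[Z'\to Z^{(q)}\vee\bigvee_c(A_c\cup_{a_c}e^q).\]
Let $u_c\in H^{q-4}(Z';\F_3)$ be the pullback of the bottom class of the summand indexed by $c$. The classes $\Pone u_c$ span $H^q(Z';\F_3)$. Every class in $H^4(Z';\Z)$ is pulled back from the first summand, and so has zero product with each $u_c$. The class $\alpha$ lives in $Z^{(q-1)}$, where the $u_c$ vanish. Thus $Z'$ satisfies $(*)$.

The map $Z'\to Z^{(q)}$ is a rational equivalence. Take a Moore--Postnikov factorization $Z'\to Z''\to Z$ in which the first map is $q$-connected, while the second is injective on $\pi_q$ and bijective on higher homotopy groups. Then $Z''\to Z$ is a rational equivalence. Restriction from $Z''$ to $Z'$ is bijective on cohomology below degree $q$ and injective in degree $q$, so $Z''$ satisfies $(*)$.

Represent a nonzero class in $H_n(Z'';\Q)$ by a $(Z'',\xi)$-manifold $E$, and make $E\to Z''$ $(q+1)$-connected by surgery. Then $E$ satisfies $(*)$. Since $w_n(E)=0$, its Euler characteristic is even. Connected sums with $S^2\times S^{n-2}$ or $S^3\times S^{n-3}$ make it zero without affecting $(*)$. Lemma \ref{euler} now identifies $TE$.
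\end{proof}

Let $Y$ be the unit sphere bundle of $\eta\oplus\eps^{q-6}$ over $S^4$, where $\eta$ has rank $3$ and $p_1(\eta)[S^4]=4$. This is a $q$-manifold with $\chi(Y)=4$, and it has a section $\beta:S^4\to Y$ with $p_1(Y)[\beta]=4$. Put $G=Y\times S^{n-q}$.

To $(G\sqcup E)\times I$ attach a $1$-handle joining the components, a trivial $2$-handle, and a trivial $4$-handle. The last creates a new class $\theta$ in $\pi_4$. The first Pontryagin class vanishes on
\[\alpha_E-\Lambda(\beta+3\theta),\]
so this class is represented by an embedded sphere with trivial normal bundle. Attach a $5$-handle along it. We obtain a cobordism
\[W\simeq(G\vee E\vee S^2\vee S^4)\cup e^5\]
from $G\sqcup E$ to a simply connected manifold $M$. We have $\chi(W,G\sqcup E)=0$. As $W$ has odd dimension, it follows that $\chi(M)=\chi(G)+\chi(E)=8$.

\subsubsection*{Even codimension: the two implications}
Suppose that $f$ has a rational zero. Take the bundle of Lemma \ref{X}(b) with $t=4+12s$ for some integer $s$, and pull it back to $E$. It embeds in $\eps^{2q+1}$, and hence in $TE$, since $n-3\geq2q+1$. Over $G$ take the pullback of $TY$, over $S^2$ the trivial bundle, and over $S^4$ a bundle with $p_1=4s$. The resulting bundle is trivial on the attaching sphere of the $5$-cell, so it extends over $W$. The extension is Haefliger by Proposition \ref{known}(c), and Lemma \ref{transfer} gives a foliation of $M$.

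Conversely, suppose $M$ has a foliation of codimension $q$. Restriction from $W$ to $M$ is bijective on cohomology in degrees at most $n-6$. So we may regard $p=p_1(N)$, $e=e(N)$ and $e'=e(F)$ as classes on $W$. Modulo $3$, the Euler class of an oriented bundle satisfies $\Pone e'=p_1(F)e'$. By Wu's formula, $\Pone:H^{n-4}(M;\F_3)\to H^n(M;\F_3)$ is multiplication by $p_1(M)=p+p_1(F)$. Applying these facts to $ue'$, and using $[M]=[G]+[E]$ in $H_n(W)$, we obtain
\begin{equation}\label{wu}
\bigl((\Pone u-pu)\,e'\bigr)\bigl[[G]+[E]\bigr]=0\qquad\text{for all }u\in H^{q-4}(W;\F_3).
\end{equation}
Since $3$ divides $\Lambda$, a pair of mod $3$ classes of degree $q-4$ on $G$ and $E$ extends over $W$, provided when $q=8$ that the second vanishes on $\alpha_E$.

First take $u$ to be zero on $G$, and on $E$ a class as in $(*)$ with $\Pone u=e|_E$. Then \eqref{wu} gives $(ee')[E]\equiv0\pmod3$. Since $(ee')[M]=8$, it follows that $(ee')[G]\not\equiv0\pmod 3$.

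Next, let $u_Y\in H^{q-4}(Y;\F_3)$ be Poincar\'e dual to $\beta$. The class $\Pone u_Y=p_1(Y)u_Y$ generates $H^q(Y;\F_3)=H^q(G;\F_3)$. Take $u$ to be zero on $E$, and on $G$ the multiple of $u_Y$ with $\Pone u=e|_G$. Then \eqref{wu} shows that $pu_Y\neq0$, that is, $p[\beta]\not\equiv0\pmod3$. Therefore
\[p[\alpha_E]=\Lambda\bigl(p[\beta]+3p[\theta]\bigr)\neq0.\]

Rationally, $p^k$ vanishes on $M$ by Bott's theorem, and on $G$ because $p|_G$ comes from $Y$. Hence $(p^kv)[E]=0$ for every $v\in H^{n-4k}(W;\Q)$. All rational classes on $E$ extend over $W$, so $p^k|_E=0$ by Poincar\'e duality. Write $p|_E=g^*z$. Since $g$ has nonzero degree, $z^k=0$. Lemma \ref{X}(a), applied to $z|_X$, shows that $f$ has a rational zero.

\subsubsection*{Arbitrary codimension: the construction}
Assume (iii). We choose a manifold $Y$, a subcomplex $A\subset Y$, a bundle $N_0$ of rank $q$ over $Y$, and integers $j$ and $d$, as follows.
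\begin{itemize}
\item If $q\geq6$ or $n\not\equiv1\pmod4$, let $Y=A=\CP^2$, $N_0=TY\oplus\eps^{q-4}$, $j=\lfloor(n-q)/4\rfloor$ and $d=n-4-4j$. Then $d\geq q-4\geq0$ and $d\neq1$.
\item Otherwise, let $Y=(SU_3/SO_3)\mathbin{\#}(S^2\times S^3)$, and let $A=S^2\cup_2e^3$ be a spine of the punctured first summand. Put $j=(n-5)/4$ and $d=0$. Since $w_4(Y)=0$ and $b_0+b_2+b_4$ is even, a theorem of Atiyah \cite{Atiyah} gives two independent vector fields on $Y$. Let $N_0$ be the orthogonal complement of $5-q$ of them.
\end{itemize}
Let $C=\CP^{2j}$ and $G=Y\times C\times T^d$. In both cases $G$ has dimension $n$, the pullback of $N_0$ embeds in $TG$, and
\begin{equation}\label{ineq}
j\geq q,\qquad \dim A+4j>n-q.
\end{equation}
Moreover $H^*(A;\F_2)$ has a basis $1,y,y'$ in degrees $0,2,\dim A$, and $w(Y)|_A=1+y+y'$.

Let $\sigma:S^2\to A$ be the bottom cell. We enlarge $Y$ to a complex $Y_1$. In the second case, first attach a $4$-cell along the composite of $\sigma$ with the Hopf map. In either case $\sigma$ now extends to a map $\kappa$ from $\CP^2$, which in the first case is the identity. Then attach a $3$-cell along $2\sigma$, and take the wedge with $S^4$. The map $\kappa$ factors through $\CP^2\cup_2e^3$, which is rationally a $4$-sphere. So for some $\mu\geq1$ there is a class $\beta\in\pi_4(Y_1)$ with Hurewicz image $\mu(\kappa_*[\CP^2]+4[S^4])$.

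Extend $N_0$ so that $\kappa^*N_0$ is $T\CP^2\oplus\eps^{q-4}$ if $q\geq4$, and is the sum of the Hopf bundle and $\eps^1$ if $q=3$. This is possible because these bundles, like $\sigma^*N_0$, are nontrivial on $S^2$. Let $c=p_1(\kappa^*N_0)[\CP^2]$, which is $3$ or $1$. The bundle extends further over the $3$-cell. For any integer $s$, we extend it over $S^4$ with $p_1=4s$, and with Euler number $4s$ if $q=4$. This gives a bundle $N_s$ over $Y_1$ with
\begin{equation}\label{Ns}
p_1(N_s)[\beta]=\mu(c+16s).
\end{equation}
If $q=4$, then $e(N_s)[\beta]$ has the same value, since $\chi(\CP^2)=3$.

Take $X$ and $\alpha$ from Lemma \ref{X}, with $\Lambda$ divisible by $\mu$, and set
\[B_0=(Y_1\vee X)\cup_{\alpha-(\Lambda/\mu)\beta}e^5,\qquad B=B_0\times C\times S^d.\]
When $d=0$, the factors $S^d$ and $T^d$ are omitted. By \eqref{Ns} with $s=0$ and Lemma \ref{X}(c) with $t=c$, the stable tangent bundle of $Y$ extends to an oriented stable bundle $\tau_0$ over $B_0$. Let $\tau$ be the sum of the pullbacks of $\tau_0$ and $TC$ to $B$. A degree one map $T^d\to S^d$ makes $G$ into a $(B,\tau)$-manifold.

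The hypothesis (iii) implies $n\geq8k+1$ and $n-q\geq4k+2$. Perform surgery to make the map $G\to B$ $4k$-connected. Then add trivial handles of index $4k+1$ or $4k+2$ to the trace until its Euler characteristic relative to $G$ is zero; this preserves the connectivity. We obtain a cobordism $W\to B$ from $G$ to a $(B,\tau)$-manifold $M$, with handles of index at most $n-q$, such that $\chi(W,G)=0$ and $M\to B$ is $4k$-connected. In particular $\pi_1(M)=\pi_1(X)$.

\subsubsection*{Arbitrary codimension: the two implications}
Suppose that $f$ has a rational zero. Take the bundle of Lemma \ref{X}(b) with $t=c+16s$ for some $s$. By \eqref{Ns}, this bundle and $N_s$ extend together to a bundle over $B_0$. It is Haefliger, since $B_0$ is obtained from $X$ by attaching cells of dimension at most $5\leq q+2$. Pull it back to $W$ and apply Lemma \ref{transfer}.

Conversely, suppose $M$ has a foliation of codimension $q$. Since $4k>2q$, the Stiefel--Whitney and Pontryagin classes of $N$ come from unique classes $w_i$ ($i\leq q$) and $p_i$ ($2i\leq q$) on $B$. Put $w_i=0$ for $i>q$, and $w=\sum w_i$. We will use the following observation.
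\begin{itemize}
\item[$(\dagger)$] A mod $2$ class on $B$ which vanishes on $M$ vanishes on $Y\times C$. A rational class on $B$ which vanishes on $M$ vanishes on $C$.
\end{itemize}
Indeed, $M$ is homologous in $B$ to $Y\times C\times S^d$. The attaching maps show that $H_*(Y;\F_2)$ injects into $H_*(B_0;\F_2)$, and that the top rational cohomology class of $Y$ extends over $B_0$. So every mod $2$ class on $Y\times C\times S^d$ extends over $B$, as does the product of any rational class on $C$ with the top classes of $Y$ and $S^d$. Now $(\dagger)$ follows from Poincar\'e duality.

We first show that $w|_C=1$. Given $1\leq i\leq q/2$, let $m$ be the least integer with $4im>2q$. Then $4im\leq4q\leq\dim C$. By Bott's theorem and $(\dagger)$, we have $p_i^m|_C=0$. As $C$ is a complex projective space, this forces $p_i|_C=0$. Since $p_i\equiv w_{2i}^2\pmod2$, it follows that $w_{2i}|_C=0$.

Next we show that $w|_A\neq1$. Suppose otherwise. By $(\dagger)$, Wu's formulas for $\Sq^iw_t$ hold on $Y\times C$. On any subspace, they imply that the highest nonzero class $w_t$ satisfies
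\begin{equation}\label{top}
\Sq^iw_t=w_iw_t\qquad\text{for all }i.
\end{equation}
Let $x$ generate $H^2(C;\F_2)$. On $S^2\times C$, the class $w-1$ is a sum of terms $yx^b$ with $1\leq b\leq q/2$, because it vanishes on both factors. If it is nonzero, let $yx^b$ be its highest term. Then $\Sq^{2b}(yx^b)=yx^{2b}\neq0$ by \eqref{ineq}, whereas $w_{2b}\cdot yx^b=0$. This contradicts \eqref{top}, so $w=1$ on $S^2\times C$. On $A\times C$, the class $w-1$ is therefore a sum of terms $y'x^b$ with $1\leq b\leq q/2$, and the same argument shows that it is zero.

On $M$, the class $w(\tau)w^{-1}$ equals $w(F)$, and so it vanishes above degree $n-q$. By $(\dagger)$ the same holds on $A\times C$. But there it equals $w(Y)w(C)$, whose component in degree $\dim A+4j$ is $(2j+1)y'x^{2j}\neq0$. This contradicts \eqref{ineq}.

Thus $w|_A\neq1$. When $A$ is a Moore space we have $w_3=\Sq^1w_2$ on $A$, so in either case $\kappa^*w\neq1$. The map $\kappa$ lifts to $M$ up to homotopy, so $\kappa^*w$ and $\kappa^*p_1$ are the classes of a bundle over $\CP^2$. For such a bundle, $p_1$ is odd if $w_2\neq0$, and $p_1\equiv2w_4\pmod4$ if $w_2=0$. Hence $\kappa^*p_1[\CP^2]\not\equiv0\pmod4$, and
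\[p_1[\alpha]=\Lambda\bigl(\kappa^*p_1[\CP^2]+4p_1[S^4]\bigr)\neq0.\]
Finally, $H^{4k}(B;\Q)$ injects into $H^{4k}(M;\Q)$, so $p_1^k=0$ rationally by Bott's theorem. Lemma \ref{X}(a), applied to $p_1|_X$, shows that $f$ has a rational zero.
\end{proof}

\begin{rmk}\label{planes}
In case (ii), $TM$ has a subbundle of rank $q$ whether or not $f$ has a zero. The bundles $TY$ over $G$ and $g^*\xi\oplus\eps^{q-3}$ over $E$ extend over $W$, and the proof of Lemma \ref{transfer} embeds the restriction of this extension to $M$ in $TM$.
\end{rmk}

\begin{proof}[Proofs of Corollaries \ref{dichotomy} and \ref{lipschitz}]
Every $q\geq2$ occurs in Theorem \ref{main}. Together with \cite{Th1} and the undecidability of Hilbert's tenth problem over $\Q$, this gives Corollary \ref{dichotomy}.

For Corollary \ref{lipschitz}, take $M$ from case (i) with $n=8$. Find smooth semialgebraic spheres representing the given basis of $H_2(M)$, and compute upper bounds for their areas. The class $e(N)$ is represented by the pullback of an explicit $2$-form on the oriented Grassmannian. So a Lipschitz bound $L$ gives a computable bound on the coordinates of $e(N)$. These coordinates form a nontrivial integer zero of the $Q_i$. If $L$ were computable, a finite search would therefore decide whether $f$ has a rational zero.
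\end{proof}

\section{Manifolds with boundary}

A boundary component can bound the homogenizing coordinate $z_0$. This lets us work over $\Z$ instead of $\Q$.

\begin{thm}\label{boundary}
No algorithm decides whether a compact simply connected smooth $9$-manifold has a foliation of codimension two transverse to its boundary.
\end{thm}
\begin{proof}
Let $\lambda$ be the constant of Proposition \ref{realize} for $q=2$. Given an integer polynomial $f$, take the forms $Q_i$ from Lemma \ref{dioph}(c) with $D=2\lambda$. Construct the $8$-manifold $E$ from $\sum Q_i^2$ as in the proof of Theorem \ref{main}(i). After connected sums with $S^3\times S^5$ or $S^4\times S^4$, we may assume $\chi(E)=0$, so that $E$ is parallelizable by Lemma \ref{euler}. Let $\alpha\in\pi_2(E)$ correspond to the coordinate $z_0$.

Let $G=S^2\times S^6$, and let $\sigma$ generate $\pi_2(G)$. Form $W$ from $(G\sqcup E)\times I$ by attaching a $1$-handle joining the components, a $3$-handle along $\alpha-(\lambda/2)\sigma$, and two trivial $4$-handles. Then $W$ is simply connected, $\chi(W,G\sqcup E)=0$, and $W$ can be computed from $f$.

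Suppose $f$ has an integer zero. A common zero of the $Q_i$ with $z_0=1$ gives a class $y\in H^2(E)$ with $y^3=0$ and $y[\alpha]=1$. The plane bundle with Euler class $\lambda y$ is pulled back from $\CP^2$, so it is Haefliger and embeds in $TE=\eps^8$. Over $G$, take the pullback of $TS^2$. The Euler class vanishes on $\alpha-(\lambda/2)\sigma$, so these bundles extend over $W$. The handles have index at most $4$, so the extension is Haefliger. Lemma \ref{transfer} gives the required foliation.

Conversely, a foliation of $W$ transverse to the boundary induces foliations of $G$ and $E$. Let $e\in H^2(W)$ be the Euler class of its normal bundle. The splitting of $TG$ shows that $e[\sigma]$ divides $\chi(G)=4$. Hence $e[\alpha]=(\lambda/2)e[\sigma]$ divides $2\lambda$. By Bott's theorem, $e^4[E]=0$. So $e|_E$ is a common integer zero of the $Q_i$ with $z_0$ dividing $D$, and $f$ has an integer zero.

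The theorem now follows from the undecidability of Hilbert's tenth problem over $\Z$ \cite{Mat}.
\end{proof}

\end{document}
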